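\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{exttheo}{Theorem}
\renewcommand{\theexttheo}{\Alph{exttheo}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corol}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lcl}{L^{\mathrm{cl}}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\numberwithin{equation}{section}

\title[Best constant for orthonormal Strichartz estimates]
{The best constant in the Strichartz inequality for orthonormal functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a system of solutions of the linear Schr\"odinger equation in space dimension $N$ with orthonormal initial data. By an inequality of Frank, Lewin, Lieb and Seiringer, its density belongs to $L^{1+2/N}$ in time and space, with a bound that grows sublinearly in the number of functions. For a single function, the best constant is known in $1D$ and $2D$, and is attained by Gaussians.

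We compute the best constant for general orthonormal systems in $1D$ and $2D$. It is equal to the semiclassical constant, and it is never attained. In higher dimensions, we show that the best constant in the corresponding trace inequality exceeds the semiclassical one by at most an absolute factor. We deduce the leading term of the maximal Strichartz norm of small solutions of the mass-critical NLS system, uniformly in the number of components.
\end{abstract}

\maketitle

\section{Introduction}

We consider, in space dimension $N\geq 1$, the mass-critical system of nonlinear Schr\"odinger (NLS) equations
\begin{equation}
\label{NLS}
\left\{
\begin{gathered}
i\partial_t u_j+\tfrac12\Delta u_j+\gamma\rho^{\frac2N}u_j=0,\qquad \rho=\sum_j\lambda_j|u_j|^2,\\
u_{j\restriction t=0}=f_j,
\end{gathered}
\right.
\end{equation}
where $\gamma=\pm1$, $\lambda_j\geq0$, and the $f_j$ are orthonormal in $L^2(\RR^N)$. It describes fermions with occupation numbers $\lambda_j$. With one component it is the usual mass-critical NLS.

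We begin with the linear problem, for which
\begin{equation}
\label{density}
\rho(t,x)=\sum_j\lambda_j\big|e^{i\frac t2\Delta}f_j(x)\big|^2.
\end{equation}
For one function, the Strichartz inequality \cite{St77} bounds $\rho$ in $L^{1+2/N}(\RR\times\RR^N)$. Its sharp form in low dimensions is due to Foschi \cite{Fo07} (see also Hundertmark and Zharnitsky \cite{HZ06}).

\begin{exttheo}[Foschi]
\label{T:Foschi}
Let $N=1$ or $2$ and $\|f\|_{L^2}=1$. Then
$$
\iint\big|e^{i\frac t2\Delta}f\big|^{2+\frac4N}\,dt\,dx\leq
\begin{cases}1/\sqrt3,&N=1,\\ 1/2,&N=2,\end{cases}
$$
and equality is attained by Gaussians.
\end{exttheo}

For several functions, the triangle inequality gives a bound by $\sum\lambda_j$. Orthonormality yields a better one \cite{FLLS14}. Throughout the paper,
$$n=N+2,\qquad n'=\frac{N+2}{N+1}.$$

\begin{exttheo}[Frank, Lewin, Lieb, Seiringer]
\label{T:FLLS}
There is a finite constant $L$, depending only on $N$, such that every density \eqref{density} satisfies
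\begin{equation}
\label{FLLS}
\|\rho\|_{L^{1+\frac2N}_{t,x}}^{n}\leq L\,\|\lambda\|_{\ell^{n'}}^{n}.
\end{equation}
The exponent $n'$ cannot be increased.
\end{exttheo}

Denote by $L_N$ the best constant in \eqref{FLLS}. Systems with a very large number of functions behave like solutions of the free transport equation, and give the lower bound (see Section \ref{S:lower})
\begin{equation}
\label{defLcl}
L_N\geq\Lcl_N:=\frac{\pi}{2^N\int_0^\pi\sin^N\theta\,d\theta}.
\end{equation}
We call $\Lcl_N$ the semiclassical constant. Note that $\Lcl_1=\pi/4$ and $\Lcl_2=1/2$. As for the Lieb--Thirring inequalities, the basic question is whether a quantum system can do better than this limit. We answer it in the two dimensions covered by Theorem \ref{T:Foschi}.

\begin{theo}
\label{T:main}
If $N=1$ or $N=2$, then $L_N=\Lcl_N$. Explicitly, for every finite or infinite orthonormal system,
\begin{align}
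\label{main1}
\iint_{\RR\times\RR}\rho^3\,dt\,dx&\leq\frac\pi4\Big(\sum_j\lambda_j^{3/2}\Big)^{2},&&N=1,\\
\label{main2}
\iint_{\RR\times\RR^2}\rho^2\,dt\,dx&\leq\frac1{\sqrt2}\Big(\sum_j\lambda_j^{4/3}\Big)^{3/2},&&N=2,
\end{align}
and the constants are optimal. There is no maximizer: both inequalities are strict whenever $0<\|\lambda\|_{\ell^{n'}}<\infty$.
\end{theo}

\begin{remark}
The constants $\pi/4\approx0.785$ and $1/\sqrt2\approx0.707$ are larger than those of Theorem \ref{T:Foschi}. Thus Gaussians are no longer optimal when several functions are allowed.
\end{remark}

\begin{remark}
By Lemma \ref{L:classical}, inequality \eqref{main1} implies the sharp $L^{3/2}\to L^3$ inequality for the Radon transform in the plane, due to Christ \cite{Ch14}. Our proof does not use that result, and involves neither rearrangements nor compactness.
\end{remark}

In higher dimensions we do not determine $L_N$ exactly. We show that the semiclassical constant is correct up to a factor that does not depend on the dimension.

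\begin{theo}
\label{T:high}
There is an absolute constant $C$ such that for all $N\geq3$,
$$\Lcl_N\leq L_N\leq C\,\Lcl_N.$$
In particular, the best constant $L_N^{1/n}$ in the inequality between norms is equal to $(\Lcl_N)^{1/n}\big(1+O(1/N)\big)$.
\end{theo}

We return to the nonlinear problem. Let
$$I(\delta)=\sup\iint\rho^{1+\frac2N}\,dt\,dx,$$
where the supremum is over all solutions of \eqref{NLS} with finitely many components and $\|\lambda\|_{\ell^{n'}}=\delta$. No bound is imposed on the number of components, so the total mass $\sum\lambda_j$ may be arbitrarily large.

\begin{corol}
\label{C:NL}
For small $\delta>0$, all these solutions are global, and
$$I(\delta)=L_N^{1/N}\,\delta^{1+\frac2N}+O\big(\delta^{1+\frac4N}\big).$$
The leading coefficient is $\pi/4$ in $1D$ and $1/\sqrt2$ in $2D$.
\end{corol}

The maximal Strichartz norm for a single mass-critical equation was studied by Duyckaerts, Merle and Roudenko \cite{DMR11}, whose work is the starting point of this paper. They proved that it is attained for small mass. In $1D$ and $2D$ they obtained uniqueness and a two-term expansion, whose leading coefficient is given by Theorem \ref{T:Foschi}. For one function and $N\geq3$, Gaussians are local maximizers of the linear inequality \cite{GN22}; see \cite{GNO26} for mixed norms, where they can fail to be optimal. We do not address whether they are global maximizers.

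Theorem \ref{T:FLLS} was extended to a larger range of mixed norms by Frank and Sabin \cite{FS17}, and the remaining endpoints were recently treated in \cite{HT26,GHT26}. These works concern the admissible exponents. To our knowledge, the best constant in \eqref{FLLS} was not known in any dimension. The limiting inequality is the Strichartz estimate for the transport equation (see \cite{BBGL14}), that is, the endpoint bound for the X-ray transform. Its best constant was conjectured by Baernstein and Loss \cite{BL97} and found by Christ \cite{Ch14} and Drouot \cite{Dr14}. Theorems \ref{T:main} and \ref{T:high} are analogues of the results of \cite{LW00} and \cite{HLW00} on the Lieb--Thirring constants.

The proofs are different in each case. In $1D$ we split each $|u_j|^2$ into low and high frequencies, at a scale that depends on $\lambda_j$ and on the dual function. Splittings of this kind go back to Cwikel \cite{Cw77} and Rumin \cite{Ru11}, and were optimized for other inequalities in \cite{HKRV23,FHJN21,CR25}. The new point is that one explicit mollifier, given in \eqref{kappa}, loses nothing in the semiclassical limit. In $2D$ the dual function is in $L^2$ and the dual Schatten exponent is even. We then use the majorant idea of Hardy and Littlewood to discard the phases that distinguish the quantum problem from the classical one. For $N\geq3$ we use the analytic family of \cite{St77,FS17}, but replace complex interpolation by a decomposition adapted to each eigenvalue.

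Section \ref{S:lower} contains the dual formulation and the lower bound \eqref{defLcl}. Theorem \ref{T:main} is proved in Sections \ref{S:1D} and \ref{S:2D}, Theorem \ref{T:high} in Section \ref{S:high}, and Corollary \ref{C:NL} in Section \ref{S:NL}. A Mellin transform is computed in the appendix.

\section{The semiclassical lower bound}
\label{S:lower}

This section is valid in every dimension. Its goal is the following:

\begin{prop}
\label{P:lower}
For all $N\geq1$, $L_N\geq\Lcl_N$.
\end{prop}

\subsection{Duality}

The exponent conjugate to $1+2/N$ is $n/2$. For a real function $V\in L^{n/2}(\RR\times\RR^N)$, define
\begin{equation}
\label{defA}
A_V=\int_\RR B_t\,dt,\qquad B_t=e^{-i\frac t2\Delta}\,V(t,\cdot)\,e^{i\frac t2\Delta},
\end{equation}
in the sense of quadratic forms. By the usual Strichartz inequality, $A_V$ is a self-adjoint operator on $L^2(\RR^N)$ of norm at most $C\|V\|_{L^{n/2}}$. For a finite system,
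\begin{equation}
\label{pairing}
\iint V\rho\,dt\,dx=\sum_j\lambda_j\langle f_j,A_Vf_j\rangle.
\end{equation}

If $V\geq0$, then $\Tr A_V^n$ is the supremum of $\sum_j\langle f_j,A_Vf_j\rangle^n$ over finite orthonormal systems. Optimizing \eqref{pairing} first in $V$, or first in $(\lambda_j,f_j)$, we obtain the dual formulation of \cite{FLLS14}:
\begin{equation}
\label{dual}
L_N=\sup_{V\geq0,\ V\neq0}\frac{\Tr A_V^n}{\|V\|_{L^{n/2}}^n}.
\end{equation}
Since \eqref{pairing} is continuous in $V$, it is enough to let $V$ run over a dense set of nonnegative functions.

\subsection{Integrals along lines}

The classical counterpart of $A_V$ is
$$a_V(x,\xi)=\int_\RR V(t,x+t\xi)\,dt.$$
For $t\neq s$, the map $(x,\xi)\mapsto(x+t\xi,x+s\xi)$ has Jacobian $|t-s|^N$. Hence, as in \cite{Dru84}, for every $F\geq0$,
\begin{equation}
\label{Drury}
\iint\!\!\iint|t-s|^NF(t,x+t\xi)F(s,x+s\xi)\,dt\,ds\,dx\,d\xi=\Big(\iint F\Big)^2.
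\end{equation}

\begin{lemma}
\label{L:classical}
If $V\in L^{n/2}$ is continuous and nonnegative, then
$$(2\pi)^{-N}\iint a_V^n\,dx\,d\xi\leq L_N\|V\|_{L^{n/2}}^n.$$
\end{lemma}

\begin{proof}
Let $G_0(y)=\pi^{-N/4}e^{-|y|^2/2}$, $G(t)=e^{i\frac t2\Delta}G_0$ and $g_{x,\xi}(y)=e^{i\xi\cdot y}G_0(y-x)$. The projections on the unit vectors $g_{x,\xi}$ resolve the identity for the measure $(2\pi)^{-N}dx\,d\xi$. By Jensen's inequality, any bounded operator $A\geq0$ satisfies
$$\Tr A^n\geq(2\pi)^{-N}\iint\langle g_{x,\xi},Ag_{x,\xi}\rangle^n\,dx\,d\xi.$$
We apply this to $A_{V_R}$, where $V_R(t,x)=V(t,x/R)$. By Galilean invariance,
$$\langle g_{Rx,R\xi},A_{V_R}g_{Rx,R\xi}\rangle=\iint V\Big(t,x+t\xi+\frac yR\Big)|G(t,y)|^2\,dt\,dy.$$
By Fatou's lemma, the lower limit of this quantity as $R\to\infty$ is at least $a_V(x,\xi)$. Since $\|V_R\|^n_{L^{n/2}}=R^{2N}\|V\|^n_{L^{n/2}}$, the lemma follows from \eqref{dual} and a second application of Fatou's lemma.
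\end{proof}

\begin{proof}[Proof of Proposition \ref{P:lower}]
Let $b(t)=(1+t^2)^{-1}$. The change of variable $t=\tan\theta$ gives
\begin{equation}
\label{Cauchy}
\Big(\int b\Big)^n=\frac{\pi^{N+1}}{\int_0^\pi\sin^N\theta\,d\theta}\iint|t-s|^Nb(t)^{\frac n2}b(s)^{\frac n2}\,dt\,ds.
\end{equation}
This identity is preserved when $b$ is translated, dilated, or multiplied by a positive constant.

Take $V(t,x)=(1+t^2+|x|^2)^{-1}$, which is in $L^{n/2}$. Then \eqref{Cauchy} holds for each of the functions $t\mapsto V(t,x+t\xi)$. Integrating in $(x,\xi)$ and using \eqref{Drury}, we get
$$(2\pi)^{-N}\iint a_V^n\,dx\,d\xi=\Lcl_N\|V\|^n_{L^{n/2}},$$
and we conclude by Lemma \ref{L:classical}.
\end{proof}

\section{The one-dimensional case}
\label{S:1D}

Here $N=1$. We write $\rho_j=|e^{i\frac t2\Delta}f_j|^2$ and $|D|=|\partial_x|$. Define
\begin{equation}
\label{kappa}
\kappa(s)=\begin{cases}\dfrac13,&0\leq s\leq1,\\[2mm] \dfrac1{s^2}-\dfrac2{3s^3},&s\geq1.\end{cases}
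\end{equation}
The function $\kappa$ is continuous and positive, and $\int_0^\infty\kappa=1$. Moreover,
\begin{equation}
\label{gap}
\frac13-\kappa(s)=\frac{(s-1)^2(s+2)}{3s^3}>0\qquad\text{for }s>1.
\end{equation}
We will prove the following form of \eqref{main1}, with a nonnegative remainder.

\begin{prop}
\label{P:1D}
Let $V\geq0$ and $\lambda_j>0$ be such that $\iint V^{3/2}=\sum\lambda_j^{3/2}=1$. Set
$$\mu=(2\pi)^{1/3},\qquad r_j(t,x)=\mu\sqrt{\lambda_jV(t,x)}.$$
Then $\iint V\rho+\mathcal R\leq\mu/2$, where
$$\mathcal R=\frac\mu2\sum_j\lambda_j^{\frac32}\iiint V(t,x)^{\frac32}\Big(\frac13-\kappa\big(r_j(t,x)|y|\big)\Big)\rho_j(t,x-y)\,dy\,dx\,dt.$$
\end{prop}

\subsection{Preliminaries}

The first lemma is the identity of Ozawa and Tsutsumi \cite{OT98}, in its version for systems (see \cite{CHP17}). It is the only place where orthogonality is used.

\begin{lemma}
\label{L:OT}
For any finite family of complex numbers $c_j$ and any $\tau\in\RR$,
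$$\Big\||D|^{\frac12+i\tau}\sum_jc_j\rho_j\Big\|_{L^2_{t,x}}^2=\sum_j|c_j|^2.$$
\end{lemma}

\begin{proof}
Let $\varphi_j$ be the unitary Fourier transform of $f_j$, and set
$$K(\xi,\eta)=\sum_j c_j\varphi_j(\xi)\overline{\varphi_j(\eta)}.$$
Then $\|K\|_{L^2}^2=\sum|c_j|^2$, and
$$\int e^{-ikx}\sum_jc_j\rho_j(t,x)\,dx=\int K\Big(\xi+\frac k2,\xi-\frac k2\Big)e^{-itk\xi}\,d\xi.$$
By Plancherel's theorem in $t$, the integral in $t$ of the squared modulus of this expression is $2\pi|k|^{-1}\int|K(\xi+\frac k2,\xi-\frac k2)|^2d\xi$. Multiply by $|k|/2\pi$ and integrate in $k$.
\end{proof}

For $r>0$, let $\kappa_r(y)=\frac r2\kappa(r|y|)$. This is a probability density on $\RR$. Its Fourier transform is $\phi(k/r)$, where
$$\phi(k)=\int_0^\infty\kappa(s)\cos(ks)\,ds.$$

\begin{lemma}
\label{L:Mellin}
There is a function $m\in L^1(\RR)$ such that
$$1-\phi(k)=\int_\RR|k|^{\frac12+i\tau}m(\tau)\,d\tau\quad(k\neq0),\qquad\int_\RR|m(\tau)|\,d\tau=\frac{\sqrt{2\pi}}3.$$
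\end{lemma}

The proof is a direct computation, given in Appendix \ref{A:Mellin}.

\subsection{Proof of the inequality}

\begin{proof}[Proof of Proposition \ref{P:1D}]
By monotone convergence, it is enough to bound $\iint V\rho+\mathcal R$ when the sums are restricted to $j\leq J$. Then $\sum_{j\leq J}\lambda_j^{3/2}\leq1$.

\smallskip\noindent\emph{Step 1. The splitting.}
By Lemmas \ref{L:OT} and \ref{L:Mellin}, for each $r>0$ and for almost every $(t,x)$,
\begin{equation}
\label{split}
\rho_j=\kappa_r*\rho_j+\int_\RR r^{-z}\big(|D|^z\rho_j\big)\,m(\tau)\,d\tau,\qquad z=\frac12+i\tau.
\end{equation}
The function $\int\big||D|^z\rho_j\big|\,|m|\,d\tau$ is in $L^2_{t,x}$, so it is finite almost everywhere. At a point where it is finite, both terms on the right of \eqref{split} are continuous in $r$.

Using \eqref{split} first for rational $r$, we see that outside a single null set it holds for all $r>0$. We may therefore take $r=r_j(t,x)$ wherever $V(t,x)>0$. Multiplying by $\lambda_jV$, summing and integrating, we obtain
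$$\iint V\rho=\mathrm{Low}+\mathrm{High},$$
where the two terms come from the two terms on the right of \eqref{split}.

\smallskip\noindent\emph{Step 2. Low frequencies.}
We have $\lambda_jVr_j=\mu\lambda_j^{3/2}V^{3/2}$ and $\int\rho_j(t,x-y)\,dy=1$. Thus
$$\mathrm{Low}+\mathcal R=\frac\mu6\sum_{j\leq J}\lambda_j^{\frac32}\iint V^{\frac32}\leq\frac\mu6.$$

\smallskip\noindent\emph{Step 3. High frequencies.}
The factor $r_j^{-z}$ is the product of a function of $j$ and a function of $(t,x)$. Hence
$$\mathrm{High}=\int_\RR\mu^{-z}\bigg(\iint V^{1-\frac z2}\,|D|^z\sum_{j\leq J}\lambda_j^{1-\frac z2}\rho_j\;dt\,dx\bigg)m(\tau)\,d\tau.$$
Now $|V^{1-z/2}|^2=V^{3/2}$ and $|\lambda_j^{1-z/2}|^2=\lambda_j^{3/2}$. By the Cauchy--Schwarz inequality and Lemma \ref{L:OT}, the inner integral has modulus at most $1$. Since $\mu^{3/2}=\sqrt{2\pi}$, Lemma \ref{L:Mellin} gives
$$|\mathrm{High}|\leq\mu^{-\frac12}\,\frac{\sqrt{2\pi}}3=\frac\mu3.$$
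Adding the bounds of Steps 2 and 3 proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main} for $N=1$]
Discard the vanishing $\lambda_j$ and normalize $\sum\lambda_j^{3/2}=1$. Since $\mathcal R\geq0$, Proposition \ref{P:1D} and duality give
$$\iint\rho^3\leq\Big(\frac\mu2\Big)^3=\frac\pi4.$$
The constant is optimal by Proposition \ref{P:lower}.

Assume that equality holds. Then $\mathcal R=0$ for $V=\rho^2/\|\rho\|_{L^3}^2$. By \eqref{gap}, for almost every $(t,x)$ such that $V(t,x)>0$, the function $\rho_1(t,\cdot)$ vanishes outside a bounded interval centered at $x$. In particular, $e^{i\frac t2\Delta}f_1$ has compact support at two different times.

Up to a dilation and to nonvanishing factors, these two functions are Fourier transforms of each other. A nonzero function and its Fourier transform cannot both have compact support. Thus $f_1=0$, a contradiction.
\end{proof}

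\section{The two-dimensional case}
\label{S:2D}

Here $N=2$ and $n=4$. We work with the dual formulation.

\begin{prop}
\label{P:2D}
If $V\in L^2(\RR\times\RR^2)$ is real and nonzero, then
$$\Tr A_V^4<\frac12\|V\|_{L^2}^4.$$
\end{prop}

\subsection{The classical inequality}

\begin{lemma}
\label{L:Carlson}
For every nonnegative $V\in L^2(\RR\times\RR^2)$,
$$\iint a_V^4\,dx\,d\xi\leq2\pi^2\|V\|_{L^2}^4.$$
\end{lemma}

\begin{proof}
By \eqref{Drury}, it is enough to prove the following form of Carlson's inequality \cite{Ca34}: for $b\geq0$,
\begin{equation}
\label{Carlson}
\Big(\int b\Big)^4\leq2\pi^2\iint(t-s)^2b(t)^2b(s)^2\,dt\,ds.
\end{equation}
We may assume that $b$ is bounded, compactly supported and nonzero. Let $m_k=\int t^kb^2\,dt$. By the Cauchy--Schwarz inequality, for any $t_0\in\RR$ and $\ell>0$,
$$\Big(\int b\Big)^2\leq\frac\pi\ell\int\big(\ell^2+(t-t_0)^2\big)b^2\,dt.$$
The minimum of the right-hand side is $2\pi(m_0m_2-m_1^2)^{1/2}$. The double integral in \eqref{Carlson} equals $2(m_0m_2-m_1^2)$, and the lemma follows.
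\end{proof}

\subsection{Comparison with the classical problem}

Let $X$ and $P=-i\nabla$ be the position and momentum operators. For $\alpha,\beta\in\RR^2$, set $W(\alpha,\beta)=e^{i(\alpha\cdot X+\beta\cdot P)}$. We use the standard formulas
\begin{gather}
\label{Weyl}
W(\alpha,\beta)W(\alpha',\beta')=e^{\frac i2(\beta\cdot\alpha'-\alpha\cdot\beta')}W(\alpha+\alpha',\beta+\beta'),\\
\label{Moyal}
\Big\|\iint F(\alpha,\beta)W(\alpha,\beta)\,d\alpha\,d\beta\Big\|_{\HS}^2=(2\pi)^2\|F\|_{L^2(\RR^4)}^2,
\end{gather}
where $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm.

\begin{proof}[Proof of Proposition \ref{P:2D}]
Let $\widehat V(t,k)=\int e^{-ik\cdot x}V(t,x)\,dx$. For $t\neq s$, define two functions of $(\alpha,\beta)=(k+l,tk+sl)$ by
$$F_{t,s}=\frac{\widehat V(t,k)\widehat V(s,l)}{(2\pi)^4|t-s|^2},\qquad\omega_{t,s}=\frac{t-s}2\,k\cdot l.$$
Then, as an identity in $L^2(dx\,d\xi)$,
\begin{equation}
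\label{symbol}
V(t,x+t\xi)V(s,x+s\xi)=\iint F_{t,s}\,e^{i(\alpha\cdot x+\beta\cdot\xi)}\,d\alpha\,d\beta.
\end{equation}
Moreover, $\|F_{t,s}\|_{L^2}=C|t-s|^{-1}\|V(t)\|_{L^2}\|V(s)\|_{L^2}$. This is integrable over
$$\Omega_\eps=\{(t,s):|t-s|>\eps,\ |t|<1/\eps,\ |s|<1/\eps\}.$$
We introduce the functions
$$H=\iint|F_{t,s}|\,dt\,ds,\qquad H_c=\iint|F_{t,s}\cos\omega_{t,s}|\,dt\,ds.$$

\smallskip\noindent\emph{Step 1. The bound on $H$.}
Let $V^\sharp$ be the function whose Fourier transform in $x$ is $|\widehat V|$. It has the same $L^2$ norm as $V$. By \eqref{symbol} for $V^\sharp$, the function $\iint_{\Omega_\eps}|F_{t,s}|\,dt\,ds$ is the Fourier density of
$$\iint_{\Omega_\eps}V^\sharp(t,x+t\xi)V^\sharp(s,x+s\xi)\,dt\,ds,$$
whose modulus is at most $a_{|V^\sharp|}^2$. Plancherel's theorem in $\RR^4$, Lemma \ref{L:Carlson} and monotone convergence yield
\begin{equation}
\label{boundH}
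(2\pi)^2\|H\|_{L^2}^2\leq(2\pi)^{-2}\iint a_{|V^\sharp|}^4\,dx\,d\xi\leq\frac12\|V\|_{L^2}^4.
\end{equation}

\smallskip\noindent\emph{Step 2. The bound on $A_V$.}
We show that
\begin{equation}
\label{boundA}
\Tr A_V^4\leq(2\pi)^2\|H_c\|_{L^2}^2.
\end{equation}
Assume first that $\widehat V$ has compact support in $(t,k)$. Then
$$B_t=(2\pi)^{-2}\int\widehat V(t,k)\,W(k,tk)\,dk,$$
and the operator norm of $B_t$ is integrable in $t$. By \eqref{Weyl},
$$\frac12(B_tB_s+B_sB_t)=\iint F_{t,s}\cos\omega_{t,s}\;W(\alpha,\beta)\,d\alpha\,d\beta.$$
The set $\Omega_\eps$ is symmetric, so \eqref{Moyal} gives
$$\Big\|\iint_{\Omega_\eps}B_tB_s\,dt\,ds\Big\|_{\HS}^2\leq(2\pi)^2\|H_c\|_{L^2}^2.$$
These operators converge in norm to $A_V^2$ as $\eps\to0$. The Hilbert--Schmidt norm is lower semicontinuous, and \eqref{boundA} follows.

For general $V$, restrict $\widehat V$ to $|t|,|k|\leq R$. This can only decrease $H_c$, and the corresponding operators converge in norm to $A_V$ as $R\to\infty$. Lower semicontinuity gives \eqref{boundA} again.

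\smallskip\noindent\emph{Step 3. Strict inequality.}
Clearly $H_c\leq H$, and $H\in L^2$ by \eqref{boundH}. If the two functions had the same norm, we would have $\omega_{t,s}\in\pi\mathbb Z$ for almost every $(t,s,k,l)$ such that $\widehat V(t,k)\widehat V(s,l)\neq0$. But the set where $\omega_{t,s}\in\pi\mathbb Z$ is null, and $V\neq0$. Thus $\|H_c\|_{L^2}<\|H\|_{L^2}$, and the proposition follows from \eqref{boundH} and \eqref{boundA}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main} for $N=2$]
By \eqref{dual} and Propositions \ref{P:lower} and \ref{P:2D}, $L_2=1/2$. This is \eqref{main2}, together with its optimality. If $0<\|\lambda\|_{\ell^{4/3}}<\infty$, then $\rho$ is a nonzero element of $L^2$. Taking $V=\rho$ in \eqref{pairing}, which extends to infinite sums by monotone convergence, we get
$$\|\rho\|_{L^2}^2\leq\|\lambda\|_{\ell^{4/3}}\big(\Tr A_\rho^4\big)^{\frac14}<2^{-\frac14}\|\lambda\|_{\ell^{4/3}}\|\rho\|_{L^2}.$$
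Hence \eqref{main2} is strict.
\end{proof}

\section{Higher dimensions}
\label{S:high}

We now prove Theorem \ref{T:high}. In this section $N\geq3$, $w=N+1$, and $C$ denotes absolute constants.

By Stirling's formula, $\Lcl_N\geq2^{-N}\sqrt w/C$. In view of \eqref{dual} and Proposition \ref{P:lower}, it is therefore enough to show the following:

\begin{prop}
\label{P:high}
If $V\geq0$ has bounded support and takes finitely many values, then
$$\Tr A_V^n\leq C\,2^{-N}\sqrt w\;\|V\|_{L^{n/2}}^n.$$
\end{prop}

\subsection{An analytic family}

Let
$$c(z)=\frac{\Gamma\big(\frac{1+z}2\big)}{\sqrt\pi\,\Gamma\big(\frac z2\big)}.$$
This function is holomorphic near the half-plane $\re z\geq0$, where its only zero is a simple zero at $z=0$. In this half-plane $|c(z)|$ is comparable to $|z|^{1/2}$ for $|z|\geq1$. Furthermore,
\begin{equation}
\label{valuesc}
c(1)=\frac1\pi,\qquad|c(i\tau)|^2=\frac\tau{2\pi}\tanh\frac{\pi\tau}2.
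\end{equation}

\begin{lemma}
\label{L:family}
Let $F$ and $G$ be bounded, compactly supported functions from $\RR$ to a Hilbert space. The function
$$z\longmapsto c(z)\iint|t-t'|^{z-1}\langle F(t),G(t')\rangle\,dt\,dt'$$
is holomorphic for $\re z>0$ and extends continuously to $\re z\geq0$. In each strip $0\leq\re z\leq x$ it is bounded by a multiple of $(1+|z|)^{1/2}$. On the imaginary axis its modulus is at most $\|F\|_{L^2}\|G\|_{L^2}$.
\end{lemma}

\begin{proof}
For $\re z\geq1/2$, estimate the integral by its absolute value. For $0<\re z\leq1/2$, use Plancherel's theorem. The Fourier transform of $c(z)|t|^{z-1}$ is
$$2^z\,\frac{\Gamma\big(\frac{1+z}2\big)}{\Gamma\big(\frac{1-z}2\big)}\,|k|^{-z}.$$
The coefficient of $|k|^{-z}$ is $O((1+|z|)^{1/2})$ in this strip, and has modulus $1$ on the imaginary axis. Since the Fourier transforms of $F$ and $G$ are in $L^2\cap L^\infty$, dominated convergence gives the continuous extension and the bounds.
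\end{proof}

Fix $V$ as in Proposition \ref{P:high}. For each nonzero value $r$ of $V$, consider the orthogonal projection
$$\Pi_{t,r}=e^{-i\frac t2\Delta}\,\mathbf 1_{\{V(t,\cdot)=r\}}\,e^{i\frac t2\Delta}.$$
Then $B_t=\sum_rr\,\Pi_{t,r}$, and we set $B_t^\zeta=\sum_rr^\zeta\,\Pi_{t,r}$.

Let $\nu$ be the measure on quadruples $(t,r,t',r')$ given by
$$d\nu=\frac{\sqrt{rr'}}{|t-t'|}\,dt\,dt'$$
and by the counting measure in $r$ and $r'$. The times are restricted to a bounded interval outside which $V$ vanishes. Under integrals with respect to $\nu$, we write
$$\Pi=\Pi_{t,r},\qquad\Pi'=\Pi_{t',r'},\qquad s=\sqrt{rr'}\,|t-t'|.$$
Note that $\int s^x\,d\nu<\infty$ for all $x>0$. The kernel of $e^{i\frac{t-t'}2\Delta}$ has constant modulus $(2\pi|t-t'|)^{-N/2}$. Therefore
\begin{equation}
\label{defD}
\mathcal D:=\int s^w\|\Pi\Pi'\|_{\HS}^2\,d\nu=(2\pi)^{-N}\|V\|_{L^{n/2}}^n.
\end{equation}

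The operator $A_V$ is compact, by Theorem \ref{T:FLLS} and \eqref{dual}. Let $e_1,\dots,e_J$ be orthonormal eigenvectors, with eigenvalues $a_1,\dots,a_J>0$. Define
\begin{align*}
\Phi_j(z)&=c(z)\int s^z\langle\Pi e_j,\Pi'e_j\rangle\,d\nu,\\
\Phi_{jk}(z)&=c(z)\int s^z\langle e_j,\Pi e_k\rangle\langle e_k,\Pi'e_j\rangle\,d\nu.
\end{align*}
These are finite sums of functions as in Lemma \ref{L:family}, multiplied by the factors $(rr')^{(1+z)/2}$. At $z=1$ the integrals in $t$ and $t'$ separate, and
\begin{equation}
\label{atone}
\Phi_j(1)=\frac{a_j^2}\pi,\qquad\Phi_{jk}(1)=\delta_{jk}\frac{a_j^2}\pi.
\end{equation}

On the imaginary axis, we first sum over $r$ and $r'$ and then apply Lemma \ref{L:family}. We have $\int\|B_t^{(1\pm i\tau)/2}e_j\|^2dt=a_j$. Hence
\begin{equation}
\label{onaxis}
|\Phi_j(i\tau)|\leq a_j,\qquad|\Phi_{jk}(i\tau)|\leq p_{jk}\,p_{kj},\qquad\sum_kp_{jk}^2\leq a_j,
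\end{equation}
where $p_{jk}=p_{jk}(\tau)$ is the $L^2_t$ norm of $\langle e_j,B_t^{(1+i\tau)/2}e_k\rangle$. The last inequality is Bessel's inequality.

\subsection{Proof of the trace estimate}

\begin{proof}[Proof of Proposition \ref{P:high}]
Set
$$b_j=\frac w{w+1}\,\frac{a_j}\pi,\qquad S=\sum_{j\leq J}b_j^w\,a_j.$$
We will show that
\begin{equation}
\label{goal}
S\leq C\sqrt w\,\mathcal D.
\end{equation}
Since $\sum_{j\leq J}a_j^n=\pi^w(1+\frac1w)^wS\leq e\,\pi^{N+1}S$, the proposition then follows from \eqref{defD}, because the eigenvectors were arbitrary.

\smallskip\noindent\emph{Step 1. A lower bound for each eigenvalue.}
For $s>0$, define
\begin{equation}
\label{sigma}
\sigma(s)=\frac1{2\pi i}\int_{\re z=x}\frac{2c(z)}{z^2-1}\,s^z\,dz.
\end{equation}
The integral converges absolutely and does not depend on $x>1$. The function $\sigma$ is real, and is bounded by a multiple of $s^x$ for each $x>1$. By Fubini's theorem and the residue theorem,
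\begin{align*}
\int\sigma\Big(\frac s{b_j}\Big)\langle\Pi e_j,\Pi'e_j\rangle\,d\nu
&=\frac1{2\pi i}\int_{\re z=2}\frac{2\Phi_j(z)\,b_j^{-z}}{z^2-1}\,dz\\
&=\frac{\Phi_j(1)}{b_j}-\int_\RR\frac{\Phi_j(i\tau)\,b_j^{-i\tau}}{\pi(1+\tau^2)}\,d\tau.
\end{align*}
By \eqref{atone} and \eqref{onaxis}, the real part of this expression is at least $a_j/w$.

\smallskip\noindent\emph{Step 2. Summation.}
Let $Y_s$ be the self-adjoint operator that has eigenvalue $b_j^w\sigma(s/b_j)$ on $e_j$, and vanishes on the orthogonal complement of $e_1,\dots,e_J$. Step 1 gives
$$\frac Sw\leq\int\big|\Tr(Y_s\Pi\Pi')\big|\,d\nu\leq\int\|\Pi'Y_s\Pi\|_{\HS}\,\|\Pi\Pi'\|_{\HS}\,d\nu.$$
By the Cauchy--Schwarz inequality,
\begin{equation}
\label{CS}
\frac{S^2}{w^2}\leq\mathcal D\,Q,\qquad Q:=\int s^{-w}\|\Pi'Y_s\Pi\|_{\HS}^2\,d\nu.
\end{equation}
To obtain \eqref{goal}, it remains to prove that
\begin{equation}
\label{boundQ}
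Q\leq Cw^{-3/2}S.
\end{equation}

\smallskip\noindent\emph{Step 3. Mellin representation of $Q$.}
Expanding the Hilbert--Schmidt norm, we have
$$s^{-w}\|\Pi'Y_s\Pi\|_{\HS}^2=\sum_{j,k}q_{jk}(s)\,\langle e_j,\Pi e_k\rangle\langle e_k,\Pi'e_j\rangle,$$
where
$$q_{jk}(s)=(b_jb_k)^w\,s^{-w}\,\sigma(s/b_j)\,\sigma(s/b_k).$$
Since $w\geq4$, the transform $\tilde q_{jk}(z)=\int_0^\infty q_{jk}(s)s^{-z}\frac{ds}s$ is holomorphic for $\re z>-1$.

Let $0\leq x\leq1$ and $g(s)=s^{-(w+x)/2}\sigma(s)$. Then
$$s^{-x}q_{jk}(s)=(b_jb_k)^{\frac{w-x}2}\,g(s/b_j)\,g(s/b_k).$$
By \eqref{sigma} on the line $\re z=(w+x)/2\geq2$, the Fourier transform of $g$ in the variable $\log s$ is bounded by $C(w+|\tau|)^{-3/2}$. Estimating the convolution of two such functions, we get
\begin{equation}
\label{boundq}
|\tilde q_{jk}(x+i\tau)|\leq C(b_jb_k)^{\frac{w-x}2}\,w^{-\frac12}\,(w+|\tau|)^{-\frac32}.
\end{equation}
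By Mellin inversion and Fubini's theorem,
$$Q=\sum_{j,k}\frac1{2\pi i}\int_{\re z=\frac12}\tilde q_{jk}(z)\,\frac{\Phi_{jk}(z)}{c(z)}\,dz.$$
To deal with the zero of $c$ at the origin, we insert
$$1=\frac1{1-z^2}+\frac{z^2}{z^2-1}$$
in the integrand, and write accordingly $Q=Q_1+Q_2$.

\smallskip\noindent\emph{Step 4. Estimate of $Q_1$.}
For $|\re z|<1$, $(1-z^2)^{-1}$ is the Mellin transform of $\beta(s)=\frac12\min(s,1/s)$. Thus
$$Q_1=\int\int_0^\infty\beta\Big(\frac s{s'}\Big)\,(s')^{-w}\,\|\Pi'Y_{s'}\Pi\|_{\HS}^2\,\frac{ds'}{s'}\,d\nu.$$
The integrand is nonnegative, so we may use $\beta(s/s')\leq s/(2s')$. Together with \eqref{atone}, \eqref{boundq} and $a_j\leq Cb_j$, this gives
$$Q_1\leq\frac12\sum_{j,k}\tilde q_{jk}(1)\frac{\Phi_{jk}(1)}{c(1)}=\frac12\sum_j\tilde q_{jj}(1)\,a_j^2\leq Cw^{-2}S.$$

\smallskip\noindent\emph{Step 5. Estimate of $Q_2$.}
The function $z^2/\big((z^2-1)c(z)\big)$ is regular in the strip $0\leq\re z\leq1/2$. By Lemma \ref{L:family} and \eqref{boundq}, we may move the contour to the imaginary axis.

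We have $\frac{\tau^2}{1+\tau^2}\leq\tanh\frac{\pi|\tau|}2\leq1$. Hence, by \eqref{valuesc},
$$\frac{\tau^2}{(1+\tau^2)|c(i\tau)|}\leq\sqrt{\frac{2\pi}{|\tau|}}.$$
Furthermore, by \eqref{onaxis},
$$\sum_{j,k}(b_jb_k)^{\frac w2}\,|\Phi_{jk}(i\tau)|\leq\frac12\sum_{j,k}\big(b_j^wp_{jk}^2+b_k^wp_{kj}^2\big)\leq S.$$
Using \eqref{boundq} with $x=0$, we obtain
$$|Q_2|\leq CS\,w^{-\frac12}\int_\RR|\tau|^{-\frac12}(w+|\tau|)^{-\frac32}\,d\tau\leq Cw^{-\frac32}S.$$
This proves \eqref{boundQ}, and completes the proofs of Proposition \ref{P:high} and Theorem \ref{T:high}.
\end{proof}

\section{Estimate of the maximum for the nonlinear system}
\label{S:NL}

Corollary \ref{C:NL} follows from the small data argument of \cite{CW90}, applied to vector-valued functions.

\begin{proof}[Proof of Corollary \ref{C:NL}]
Let $p=2+4/N$ and $U=(\sqrt{\lambda_j}\,u_j)_j$, so that $\rho=|U|^2$. Let $U_0$ be the linear evolution of $U(0)$. The system \eqref{NLS} reads
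$$U(t)=U_0(t)+i\gamma\int_0^te^{i\frac{t-s}2\Delta}\big(|U|^{\frac4N}U\big)(s)\,ds.$$
The integral operator is bounded from $L^{p'}_{t,x}$ to $L^p_{t,x}$. By the Marcinkiewicz--Zygmund theorem, it is also bounded on $\ell^2$-valued functions, with a norm independent of the number of components.

By the definition of $L_N$,
$$\|U_0\|_{L^p}^p\leq L_N^{1/N}\delta^{1+\frac2N},$$
and the right-hand side is the supremum of the left-hand side over all admissible data. For small $\delta$, the contraction principle in a ball of $L^p_{t,x}(\ell^2)$ gives a global solution such that
$$\|U\|_{L^p}\leq2\|U_0\|_{L^p}\leq C\delta^{\frac12},\qquad\|U-U_0\|_{L^p}\leq C\delta^{\frac12+\frac2N},$$
with $C$ depending only on $N$. Therefore
$$\big|\|U\|_{L^p}^p-\|U_0\|_{L^p}^p\big|\leq C\delta^{\frac p2+\frac2N}=C\delta^{1+\frac4N}.$$
Taking the supremum gives the expansion of $I(\delta)$. The values in $1D$ and $2D$ are given by Theorem \ref{T:main}.
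\end{proof}

\appendix
\section{The Mellin transform of the mollifier}
\label{A:Mellin}

We prove Lemma \ref{L:Mellin}. For $-1<\re z<1$, the definition \eqref{kappa} gives
$$\int_0^\infty\kappa(s)s^z\,ds=\frac1{3(1+z)}+\frac1{1-z}-\frac2{3(2-z)}=\frac2{(1+z)(1-z)(2-z)}.$$
For $0<\re z<1$ and $s>0$, we have the classical formula
$$\int_0^\infty(1-\cos ks)\,k^{-z}\,\frac{dk}k=s^z\,\frac{\Gamma(1-z)\cos\frac{\pi z}2}z.$$
Since $1-\phi(k)=\int_0^\infty\kappa(s)(1-\cos ks)\,ds$, Fubini's theorem yields
$$M(z):=\int_0^\infty\big(1-\phi(k)\big)\,k^{-z}\,\frac{dk}k=\frac{2\,\Gamma(1-z)\cos\frac{\pi z}2}{z(1-z)(1+z)(2-z)},$$
with absolute convergence.

On the line $z=\frac12+i\tau$,
$$|\Gamma(1-z)|^2=\frac\pi{\cosh\pi\tau},\qquad\Big|\cos\frac{\pi z}2\Big|^2=\frac{\cosh\pi\tau}2.$$
Hence
$$\Big|M\Big(\frac12+i\tau\Big)\Big|=\frac{\sqrt{2\pi}}{\big(\frac14+\tau^2\big)\big(\frac94+\tau^2\big)},$$
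which is integrable. As $\phi$ is continuous and even, Mellin inversion gives the representation in Lemma \ref{L:Mellin}, with $m(\tau)=\frac1{2\pi}M(\frac12+i\tau)$. Finally,
$$\int_\RR\frac{d\tau}{\big(\frac14+\tau^2\big)\big(\frac94+\tau^2\big)}=\frac{2\pi}3,$$
so that $\int|m|=\sqrt{2\pi}/3$. \qed

\end{document}
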